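# Infinitely many nodal solutions of the Yamabe equation without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Yamabe equation on a closed manifold of positive Yamabe type has infinitely many sign-changing solutions if the dimension is between 3 and 11, or the metric is locally conformally flat, or the Weyl tensor has no zero. Each solution has exactly two nodal domains. No symmetry or nondegeneracy is assumed. Together with a theorem of Ammann and Humbert, this shows that every closed manifold of positive Yamabe type carries a sign-changing solution.

## 1. Introduction

Let $(M,g)$ be a smooth, closed, connected Riemannian manifold of dimension $n\ge3$, with Weyl tensor $W$. Assume that it has positive Yamabe type, meaning that $L_g=-\Delta_g+\frac{n-2}{4(n-1)}R_g$ is positive. We study sign-changing (nodal) solutions of
$$L_gu=|u|^{4/(n-2)}u.\tag{1.1}$$

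Clapp and Micheletti [CM] found several solutions with two nodal domains for a singularly perturbed subcritical analogue of (1.1), on an arbitrary closed manifold. For (1.1) itself there is neither compactness nor a small parameter. The best previous results known to us are the following.

- There are infinitely many nodal solutions on the round sphere (Ding [D]; see also [DMPP, FP]) and on manifolds with suitable symmetries (Clapp–Fernández [CF]).
- There is one nodal solution, with two nodal domains, if $n\ge11$ and $g$ is not locally conformally flat (Ammann–Humbert [AH]).
- The same holds for $n=10$ if $R_g^2<\frac5{28}|W|^2$ everywhere (Clapp–Pistoia–Tavares [CPT]). These authors describe existence on an arbitrary manifold as largely open.
- For $3\le n\le10$, the minimization problem of [AH] has no solution for metrics near the round one (Premoselli–Vétois [PV2]).

**Theorem 1.1.** *Let $(M,g)$ have positive Yamabe type, and assume one of the following:*

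*(a) $3\le n\le 11$;*

*(b) $g$ is locally conformally flat;*

*(c) $W(x)\neq0$ for every $x\in M$.*

*Then for every large $k\in4\mathbb N$, equation (1.1) has a sign-changing solution $u_k$ with exactly two nodal domains and*
$$\int_M|u_k|^{2n/(n-2)}=k\,\big(\tfrac{n(n-2)}4\big)^{n/2}|S^n|+O(1).$$

For $n\ge4$, condition (c) is open and dense in the $C^\infty$ topology, by jet transversality. In the cases not covered by Theorem 1.1, [AH] applies. Hence:

**Corollary 1.2.** *Every closed connected manifold of positive Yamabe type and dimension $n\ge3$ has a sign-changing solution of (1.1) with exactly two nodal domains. In every dimension, there are infinitely many for an open dense set of such metrics.*

We do not obtain infinitely many solutions when $n\ge12$ and $W$ vanishes somewhere but not identically.

**Method.** The crown solution of del Pino, Musso, Pacard and Pistoia [DMPP] consists of $k$ small bubbles on a great circle of $S^n$ and one large bubble of the opposite sign. Seen from one of the small bubbles, all the others form a cluster of diameter about $1/k$, with scales at most about $k^{-2}$. We replace that one small bubble by a positive solution on $M$.

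The cluster has stiffness about $k^{2-n}$, while the Weyl tensor perturbs its energy by $|W|^2k^{-8}$. When the stiffness dominates, it fixes the size of the cluster, and the remaining parameters range over a compact set. When $n\ge10$ and $W$ has no zero, we instead place the whole crown in a small ball and maximize over all placements.

Several ideas come from earlier work. Using the number of bubbles as the parameter is due to Wei and Yan [WY]. Musso and Wei [MW] studied the nondegeneracy of the crown through circulant matrices; we need a quantitative version, which we prove here. Concentrating crowns are used as building blocks in [DMW, SWY]. Gluing to a degenerate solution by analyticity follows Robert and Vétois [RV]. The pairing of $W$ with a nodal bubble appears in [PV1].

**Notation.** Put $\nu=n-2$, $p=(n+2)/\nu$ and $q=2n/(n+2)$, so that $L^q\subset H^{-1}$. We rescale (1.1) to $L_gu=f(u):=\frac{n\nu}4|u|^{p-1}u$. Its functional is
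$$J_g(u)=\tfrac12\|u\|^2-\int F(u),\qquad \|u\|^2=\int uL_gu,\qquad F(u)=\int_0^uf.$$
For a diffeomorphism $\Psi$ and a positive function $m$,
$$J_g(u)=J_{g'}(m\,u\circ\Psi),\qquad g'=m^{-4/\nu}\Psi^*g.\tag{1.2}$$

On the unit sphere $(S^n,g_0)$ we write $J=J_{g_0}$ and $\mathsf S=J(1)$. The *bubbles* are the conformal images of the solution $1$:
$$U_{x,\lambda}(\zeta)=\lambda^{\nu/2}\big(\lambda^2+\tfrac{1-\lambda^2}4|\zeta-x|^2\big)^{-\nu/2}.$$
For a bubble $U$, let $\mathbf Y:S^n\to S^n\subset\mathbb R^{n+1}$ be a conformal map with $\mathbf Y^*g_0=U^{4/\nu}g_0$. Since $J''(1)=-\Delta-n$, the kernel of $J''(U)$ is spanned by the components of $U\mathbf Y$.

We write $X\lesssim X'$ for $X\le CX'$. We write $X\preceq X'$, or $X=\tilde O(X')$, for $|X|\le C(\log k)^CX'$. Constants do not depend on $k$, and $o(1)$ refers to $k\to\infty$.

## 2. The approximate crown

Let $d=1/k$. For $j\in\mathbb Z_k$ put
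$$\theta_j=2\pi j/k,\qquad e_j=(\cos\theta_j,\sin\theta_j,0)\in S^n,\qquad s_j=|e_j-e_0|,\qquad C_0=\sum_{j\ne0}s_j^{-\nu}.$$
"The circle" is the great circle through the $e_j$. "Invariant" refers to the group $D_k\times O(n-1)$ preserving this polygon. For $\Lambda=(4\lambda)^{\nu/2}\in[\frac1{2C_0},\frac2{C_0}]$, set
$$U_j=U_{e_j,\lambda},\qquad\psi=\sum_jU_j,\qquad\epsilon=\Lambda^2k^\nu .$$
For $n\ge4$ we have $\lambda\asymp k^{-2}$ and $\epsilon\asymp k^{-\nu}$. For $n=3$ both carry an extra factor $(\log k)^{-2}$.

Let $B_j=B(e_j,d)$, let $\Omega=S^n\setminus\bigcup B_j$, and let $\Sigma_j$ be the Voronoi cell of $e_j$. Define
$$r_j=|\zeta-e_j|+\lambda,\qquad r=\min_jr_j,\qquad\omega=\big(d/(r+d)\big)^{n-3}.$$
Direct summation and integration give
$$U_j\asymp\Lambda r_j^{-\nu},\quad f'(U_j)\asymp\lambda^2r_j^{-4},\quad\sum_{j:\,r_j\ge d/4}U_j\lesssim\omega,\quad\int_{\Sigma_j}\omega r^{-2}\preceq\epsilon.\tag{2.1}$$

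**Lemma 2.1.** *For $\phi\in H^1(S^n)$,*
$$\int r^{-2}\phi^2\preceq\|\phi\|^2,\qquad\sum_j\|\phi\|^2_{L^{p+1}(B(e_j,k^{-3/2}))}\lesssim\|\phi\|^2.$$

*Proof.* For $\rho\le d$, let $\bar\phi_j$ be the mean of $\phi$ on $B(e_j,\rho)$. The Gram matrix of these functionals in $H^{-1}$ has diagonal entries $O(\rho^{-\nu})$ and other entries $O(s_{i-j}^{-\nu})$. Hence $\rho^\nu\sum\bar\phi_j^2\lesssim(1+\rho^\nu C_0)\|\phi\|^2$. Apply the Hardy and Sobolev inequalities to $\phi-\bar\phi_j$, with $\rho=d$ and $\rho=k^{-3/2}$ respectively. On $\Omega$, use Hardy's inequality in the directions normal to the circle, in its logarithmic form if $n=3$. ∎

Let $\vartheta_j$ be a radial cutoff equal to $1$ on $\frac12B_j$ and supported in $B_j$. Put $\tilde\psi=(1-\sum\vartheta_j)\psi$.

**Lemma 2.2.** *There are $\Lambda$ and an invariant $b=1+w\in C^3(S^n)$ such that*
$$L_{g_0}b=f(b-\tilde\psi),\qquad b(e_0)=\sum_{j\neq0}U_j(e_0),\tag{2.2}$$
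*with $\|w\|_\infty=o(1)$, $\|w\|_{H^2}^2\lesssim k\epsilon$ and $|w|+|\nabla w|+(r+d)|\nabla^2w|\lesssim\omega$.*

*Proof.* We have $\tilde\psi\lesssim\omega$, and $\tilde\psi\lesssim\log(3/r)/\log k$ if $n=3$. So $\tilde\psi$ is bounded, tends to $0$ in every $L^m$ with $m<\infty$, and satisfies $\|\tilde\psi\|_2^2\lesssim k\epsilon$.

The operator $-\Delta-n$ is invertible on invariant functions. A contraction in $C^0$ therefore gives a solution $w$ of the first equation, continuous in $\Lambda$, with the first two bounds.

This equation has the form $(L_{g_0}-h)w=-h\tilde\psi$, where $h$ is bounded and tends to $f'(1)$ in every $L^m$. On invariant functions, the inverse of $L_{g_0}-h$ has kernel $O(|\zeta-\zeta'|^{2-n})$, by iteration of the resolvent identity. Convolution of $\omega$ with $|\zeta-\zeta'|^{1-n}$ is $O(\omega)$. This bounds $w$ and $\nabla w$, and interior estimates bound $\nabla^2w$.

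Finally, $\sum_{j\ne0}U_j(e_0)=\Lambda C_0+o(1)$. The intermediate value theorem gives the second equation. ∎

Fix this $\Lambda$, and put $\mathcal U=\psi-b$ and $A_j=\mathcal U-U_j$. Then $A_j(e_j)=0$ by (2.2), and $\nabla A_j(e_j)=0$ by symmetry. Hence on $B_j$,
$$|A_j|+r|\nabla A_j|\lesssim(r/d)^2,\qquad|f'(\mathcal U)-f'(U_j)|\,U_j\preceq(d/r)^2.\tag{2.3}$$
The error $E=L_{g_0}\mathcal U-f(\mathcal U)$ equals $\sum f(U_j)$ on $\Omega$ and is $\tilde O((d/r)^2)$ on each $B_j$. Therefore
$$\|E\|_q^2+k^{-1}\|E\|_2^2+\int|E|(1+\psi)\preceq\epsilon/k.\tag{2.4}$$
Also $J(\mathcal U)=\frac12\int E\,\mathcal U+\frac\nu4\int|\mathcal U|^{p+1}=(k+1)\mathsf S+o(1)$.

## 3. The second variation

### 3.1 Moving the bubbles

Let $y=(a_j,\xi_j)_j$, where $a_j\in\mathbb R$ and $\xi_j=(t_j,v_j)\in\mathbb R\times\mathbb R^{n-1}=T_{e_j}S^n$. Here $t_j$ is the component tangent to the circle. Let $U_j^y$ be the bubble with centre $\exp_{e_j}\xi_j$ and scale $\lambda\exp(2a_j/\nu)$, and put
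$$\mathcal U_y=\sum U_j^y-b,\qquad\mathcal E(y)=J(\mathcal U_y).$$
Write $Z=\sum Z_j$ for the derivative of $\mathcal U_y$ at $0$ in the direction $y$. Define
$$\sigma_j=\sum_{|i-j|\le1}\big(|a_i|+|\xi_i|+k|\xi_i-\xi_j|\big),\qquad|y|^2=\sum\sigma_j^2 .$$
Then $|\xi_j|\lesssim k^{-1/2}|y|$. The discrete Hardy–Littlewood maximal function $\sigma^*$ of $\sigma$ satisfies $\sum(\sigma_j^*)^2\lesssim|y|^2$.

Using unitary Fourier coefficients, indexed by $-k/2<l\le k/2$, define a second norm by
$$[y]^2=|y|^2+\sum_lh_l\big(|\hat a_l-il\hat t_l|^2+(1+l^2)|\hat v_l|^2\big).$$
Here $h_l=\log\frac k{1+|l|}$ if $n=3$, and $h_l=1$ otherwise. Thus $|y|\le[y]\preceq|y|$.

We realize these motions by diffeomorphisms. Cut off the conformal dilation field at $e_j$ between $\frac32B_j$ and $2B_j$. The resulting flows give a diffeomorphism $\delta_a$ which dilates $B_j$ by $\exp(2a_j/\nu)$.

Let $K_j\in\mathfrak{so}(n+1)$ be the infinitesimal rotation in the plane of $e_j$ and $\xi_j$ with $K_je_j=\xi_j$. Put $K(\zeta)=\sum\chi_j(\zeta)K_j$. Here $(\chi_j)$ is a partition of unity in the angular variable at scale $d$, multiplied by a fixed cutoff around the circle, with $\chi_j=1$ on $3B_j$. For $|y|$ below a small constant, set
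$$\Psi_y(\zeta)=\exp(K(\zeta))\,\delta_a(\zeta),\qquad m_y=(\operatorname{Jac}\delta_a)^{\nu/2n},$$
$$T_y^{-1}u=m_y\,u\circ\Psi_y,\qquad g_y=m_y^{-4/\nu}\Psi_y^*g_0.$$

By (1.2), $J(T_yu)=J_{g_y}(u)$. On $B_j$ the map $\Psi_y$ is conformal, $g_y=g_0$, and $T_y^{-1}U_j^y=U_j$. The total volume of $g_y$ is constant. For directional derivatives of order $1\le i\le3$, with $\sigma_j$ computed from the direction,
$$|\partial_y^ig_y|\lesssim\sigma_j^i\,1_{\Omega},\qquad|\partial_y^iR_{g_y}|\lesssim k^2\sigma_j^i\,1_{2B_j\setminus B_j}\qquad\text{on }\Sigma_j.\tag{3.1}$$

Let $\dot\Phi$ and $\ddot\Phi$ be the first and second derivatives of $\Phi_y=T_y^{-1}\mathcal U_y$ at $0$ in the direction $y$.

**Lemma 3.1.** *On $\Sigma_j$ we have $|\dot\Phi|+r|\nabla\dot\Phi|\lesssim\sigma_j^*\omega$ and $|\ddot\Phi|\lesssim|y|^2$. Consequently $\|\dot\Phi\|^2\preceq\epsilon|y|^2$, and $|Z-Z_j|\preceq\sigma_j^*r/d^2$ on $B_j$.*

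*Proof.* Join $e_i$ to $\zeta\in\Sigma_j$ by following the circle to $e_j$ and then staying in $\Sigma_j$. Integrating $|\nabla\dot\Psi|$ along this path shows that $\partial_y\log|\Psi_y\zeta-\Psi_ye_i|$ is $O(\sigma_j^*)$, with gradient $O(\sigma_j^*/r_i)$ outside $B_i$.

Thus the $i$-th bubble contributes $O((\sigma_j^*+|a_i|)U_i)$ to $|\dot\Phi|+r|\nabla\dot\Phi|$ outside $B_i$, and nothing inside $B_i$. Sum over $i$ using (2.1), and use Lemma 2.2 for $b$. The second derivative is bounded in the same way, with $|y|^2$ in place of $\sigma_j^*+|a_i|$.

On $B_j$ we have $\dot\Phi=Z-Z_j+\dot mA_j+\dot\Psi\cdot\nabla A_j$. The last claim follows from (2.3) and $d^2\preceq r$. ∎

**Lemma 3.2.** *We have $\|J''(\mathcal U)Z\|_q+\|Z\|_1=o(\sqrt\epsilon\,[y])$. Moreover, for each fixed $\rho>0$,*
$$\sup_{r\ge\rho}|Z|=o(\sqrt\epsilon\,[y]).\tag{3.2}$$

*Proof.* Where $r\ge\rho$, we have $|Z|\le C_\rho\Lambda\sqrt k\,|y|$. This proves (3.2) for $n\ge4$. For $n=3$, up to a negligible error,
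$$Z=\Lambda\sum_j\big(a_jG(\theta_j)+t_jG'(\theta_j)+v_j\cdot\tilde G(\theta_j)\big),$$
where $G$ and $\tilde G$ are smooth and periodic, uniformly in $\zeta$. Their Fourier coefficients decay rapidly, and they pair with $\hat a_l-il\hat t_l$ and $\hat v_l$. Hence $|Z|\le C_\rho\sqrt{\epsilon/\log k}\,[y]$.

Now write $J''(\mathcal U)Z=\sum f'(U_j)Z_j-f'(\mathcal U)Z$. We split this into three parts.

First, on $B_j$, (2.3) and Lemma 3.1 give $|f'(U_j)Z_j-f'(\mathcal U)Z|\preceq\sigma_j^*d^2r^{-3}$. Since $\|d^2r^{-3}\|^2_{L^q(B_j)}\preceq\epsilon/k$, these terms have total squared $L^q$ norm $\tilde O(k^{2/n-1}\epsilon|y|^2)$.

Second, $\sum_j\|f'(U_j)Z_j\|_{L^q(S^n\setminus B_j)}\preceq\sqrt k\,d^{n/2}|y|$.

Third, $f'(\mathcal U)$ is bounded on $\Omega$, and $|Z_j|\lesssim\sigma_j\Lambda r_j^{1-n}$. For $n\ge4$, the triangle inequality gives $\|Z\|_{L^q(\Omega)}\preceq\sqrt{\epsilon/k}\,|y|$. For $n=3$, the function $|\zeta-e_0|^{-2}$ lies in $L^q$, so $\|Z\|_{L^q(r<\rho)}\le c(\rho)\sqrt\epsilon\,|y|$ with $c(\rho)\to0$ as $\rho\to0$. Combine this with (3.2).

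The $L^1$ bound follows from the third part and $\int_{B_j}|Z|\preceq\sigma_j^*d^{n-1}$. ∎

### 3.2 The model Hessian

The scalar product of two bubbles satisfies the standard expansion
$$\langle U_{x,\lambda},U_{x',\lambda'}\rangle=c_n\Lambda\Lambda'|x-x'|^{-\nu}\big(1+O(\lambda/|x-x'|)\big)\qquad(\lambda'\asymp\lambda\ll|x-x'|),\tag{3.3}$$
which may be differentiated in the centres and logarithmic scales. Let $H$ be the Hessian at its critical point $y=0$ of the rotation-invariant function
$$c_n\Lambda^2\Big(C_0\sum_j\exp a_j-\tfrac12\sum_{i\ne j}\exp(a_i+a_j)\,|\exp_{e_i}\xi_i-\exp_{e_j}\xi_j|^{-\nu}\Big).$$
Let $Y=\{y:\xi_0=0,\ v_{k/4}=0\}$.

**Lemma 3.3.** *On $(Y,[\cdot])$, the form $H/\epsilon$ and its inverse are bounded uniformly in $k$.*

*Proof.* Summing over $m\ne0$, put
$$C_l=\sum\frac{\cos l\theta_m}{s_m^\nu},\qquad S_l=\sum\frac{\sin\theta_m\sin l\theta_m}{s_m^{\nu+2}},\qquad D_l=\sum\frac{1-\cos l\theta_m}{s_m^{\nu+2}}.$$
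For $s=2\sin(\theta/2)$ we have
$$(s^{-\nu})'=-\nu s^{-\nu-2}\sin\theta,\qquad(s^{-\nu})''=\nu(\nu+1)s^{-\nu-2}-\tfrac{\nu^2}4s^{-\nu}.\tag{3.4}$$
It follows that $H/(c_n\Lambda^2)$ acts on $\hat v_l$ by $\nu(D_l-D_1)$, on $\hat a_0$ by $-C_0$, and on $\hat t_0$ by $0$. For $1\le l\le k/2$, its matrix in the variables $(\hat a_l,il\hat t_l)$ is
$$-\begin{pmatrix}C_l&-\nu S_l/l\\-\nu S_l/l&G_l/l^2\end{pmatrix},\qquad G_l=\nu(\nu+1)D_l-\tfrac{\nu^2}4(C_0-C_l).\tag{3.5}$$

The modes $\hat t_0$ and $\hat v_{\pm1}$ are the infinitesimal rotations, and $Y$ is a complement to them. The corresponding projections are uniformly bounded, because $k|t_j|^2+kh_0|v_j|^2\lesssim[y]^2$. So it suffices to treat the other modes.

*Case $n\ge4$.* Let $\mathsf D(\theta)=2\sum_{m\ge1}(1-\cos m\theta)m^{-\nu-2}$ and $\theta=2\pi l/k$. By dominated convergence, uniformly in $l$,
$$(2\pi/k)^\nu\big(C_l,\ S_l/l,\ D_l/l^2,\ (C_0-C_l)/l^2\big)=\big(\mathsf D'',\ \mathsf D'/\theta,\ \mathsf D/\theta^2,\ 0\big)+o(1).$$
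Hence $D_l-D_1\asymp k^\nu l^2$ for $l\ge2$. The limiting determinant in (3.5) is
$$\frac\nu{2\theta^2}\Big((\nu+1)(2\mathsf D\mathsf D''-\mathsf D'^2)-(\nu-1)\mathsf D'^2\Big).$$
The identity $m^{-\nu}=\Gamma(\nu)^{-1}\int_0^\infty t^{\nu-1}\exp(-mt)\,dt$ expresses $\mathsf D'''$ as a positive superposition of derivatives of Poisson kernels. So $\mathsf D'''<0$ on $(0,\pi)$. Since $(2\mathsf D\mathsf D''-\mathsf D'^2)'=2\mathsf D\mathsf D'''$, the determinant is negative on $(0,\pi]$. Its limit at $0$ is also negative, as $\nu>1$. It is therefore bounded away from zero.

*Case $n=3$.* Here $C_l=\frac k\pi(h_l+O(1))$, and
$$\gamma_l:=C_{l-1}-C_l=\cot\tfrac{(2l-1)\pi}{2k},\qquad D_{l+1}-2D_l+D_{l-1}=C_l,\qquad2S_l=D_{l+1}-D_{l-1}.$$
Put $P_i=\sum_{m=1}^l\big(\frac{m-1/2}l\big)^i\gamma_m$. Each of $P_1$, $P_2$ and $P_1-P_2$ is comparable to $k$. Summation gives
$$S_l/l=C_l+P_1,\qquad G_l/l^2=C_l+2P_1-P_2.$$
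The sequence $S_l$ is concave on $[0,k/2]$ and vanishes at both ends. So $C_l+P_1\ge0$.

In the variables $(\hat a_l-il\hat t_l,\ il\hat t_l)$, the matrix (3.5) becomes $\begin{pmatrix}-C_l&P_1\\P_1&P_2\end{pmatrix}$. Its determinant has absolute value
$$P_2(C_l+P_1)+P_1(P_1-P_2)\asymp k^2h_l.$$
This is the required bound, since the two variables have weights $h_l$ and $1$ in $[y]^2$.

The same formulas give $D_l\asymp kl^2h_l$ and $D_l/l^2=\frac k{2\pi}(h_l+O(1))$. Hence $D_l-D_1\asymp kl^2h_l$ for $l\ge2$. ∎

**Lemma 3.4.** $\mathcal E''(0)[y,y]=H[y,y]+o(\epsilon[y]^2)$.

*Proof.* Fix $\rho>0$ and consider the invariant quadratic form
$$R[y]=\mathcal E''(0)[y,y]-H[y,y]+\int_{r\ge\rho}f'(\mathcal U)Z^2.$$
The last term is $o(\epsilon[y]^2)$ by (3.2). Denote the entries of $R$ by $R_{ij}^{\alpha\beta}$, where an upper index is $0$ for a scale variable and $1$ for a position variable. We claim that, with $0^0=1$,
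$$\sum_{j,\alpha,\beta}s_j^{\alpha+\beta}|R_{0j}^{\alpha\beta}|\lesssim(\rho+o(1))\epsilon.\tag{3.6}$$

For $j\ne0$, the entries of $\mathcal E''(0)$ are $-\langle Z_0,Z_j\rangle-\int\mathcal V_jZ_0Z_j$, where $\mathcal V_j=f'(\mathcal U)-f'(U_0)-f'(U_j)$. By (3.3), the first term is the entry of $H$, with total error $o(\epsilon)$ in (3.6). Since $s_j\le r_0+r_j$, symmetry bounds the remaining contribution by
$$o(\epsilon)+C\sum_{j\ne0}\int_{r<\rho}|\mathcal V_j|\,\frac{U_0}{r_0}\,U_jr_j.$$
On $B_0\cup B_j$, (2.3) gives $|\mathcal V_j|\preceq d/r$. These regions contribute $\tilde O(\epsilon/k)$ in total. Elsewhere $|\mathcal V_j|\lesssim1+\lambda^2r^{-4}$, and
$$\sum_{j:\,\zeta\notin B_j}U_jr_j\lesssim\Lambda k^\nu,\qquad\int_{\{r<\rho\}\setminus B_0}(1+\lambda^2r^{-4})\frac{U_0}{r_0}\lesssim\Lambda(\rho+o(1)).$$
For $n=3$, the last bound uses $\lambda k^2\to0$.

The diagonal scale entry of $H$ is zero. That of $\mathcal E''(0)$ is $\int(f'(U_0)-f'(\mathcal U))(\partial_aU_0)^2+\int E\,\partial_a^2U_0$. The same bounds and (2.4) apply to it. This proves (3.6).

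Next use $\sum_i|\xi_{i+j}-\xi_i|^2\lesssim s_j^2|y|^2$. By invariance, $v$ decouples from $(a,t)$, and the mixed $a,t$ entries are odd in $j$. So (3.6) gives constants $\gamma_t,\gamma_v$ with
$$R[y]=\gamma_t\sum t_j^2+\gamma_v\sum|v_j|^2+O\big((\rho+o(1))\epsilon|y|^2\big).$$

We bound these constants by rotation invariance. Let $X$ be a Killing field of unit size and $y_X=(0,X(e_j))_j$. Differentiate the identity $J'(\mathcal U_y)[X\mathcal U_y]=0$ in the direction $y_X$. Since $\partial_\xi\mathcal E(0)=0$ by symmetry, Lemmas 2.2 and 3.2 give
$$|\mathcal E''(0)[y_X,y_X]|=|J''(\mathcal U)[Z,Xb]|=o(\sqrt\epsilon\,[y_X])\sqrt{k\epsilon}.$$
We have $[y_X]^2\asymp k$ for the tangential rotation and $[y_X]^2\asymp kh_0$ for a normal one. Hence $|\gamma_t|+|\gamma_v|/h_0\lesssim(\rho+o(1))\epsilon$. Since $h_0\sum|v_j|^2\lesssim[y]^2$ and $\rho$ is arbitrary, the lemma follows. ∎

## 4. Quantitative nondegeneracy

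Let $I=\mathbb Z_k\cup\{*\}$ and $U_*=U_*^y=1$. Put $\varsigma_*=-1$, and $\varsigma_j=1$ for $j\ne*$. Let $\mathbf Y_j^y$ be the conformal map associated with $U_j^y$, transported from $y=0$ by the conformal map $\Psi_y|_{B_j}$ when $j\ne*$. Define
$$\mathcal L(y,\phi,c)=J(u)+\sum_{j\in I}c_j\cdot\int(u-\varsigma_jU_j^y)(U_j^y)^p\,\mathbf Y_j^y,\qquad u=T_y(\mathcal U+\phi),\tag{4.1}$$
on $Y\times H^1(S^n)\times(\mathbb R^{n+1})^I$. We give this space the norm $(\epsilon|y|^2+\|\phi\|^2+\sum|c_j|^2)^{1/2}$.

**Proposition 4.1.**

*(i) $\|\nabla\mathcal L(0)\|^2\preceq\epsilon/k$.*

*(ii) For fixed $\beta>0$, the oscillation of $\nabla^2\mathcal L$ on the ball of radius $\sqrt\epsilon\,k^{-\beta}$ is bounded by a negative power of $k$.*

*(iii) $\nabla^2\mathcal L(0)$ and its inverse have norm $\tilde O(1)$.*

*Proof.* Write
$$\mathcal L=\mathcal G(y)+E(y)\phi+Q(y,\phi)+c\cdot(\pi(y)+P(y)\phi),\tag{4.2}$$
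where $\mathcal G=J_{g_y}(\mathcal U)$, $E(y)=J'_{g_y}(\mathcal U)$, and $Q$ is the Taylor remainder.

(i) We have $E(0)=E$ and $\mathcal G'(0)y=\int E(Z-\dot\Phi)$. The position part of $\int EZ$ vanishes by symmetry. Also $\pi_*(0)=0$ by symmetry, and $\pi_j(0)=\tilde O(d^n)$ by (2.3). Now apply (2.4).

(ii) On $\Omega$ we have $|\mathcal U+1|+r|\nabla\mathcal U|\lesssim\omega$. The constant $-1$ solves the equation, and the volume of $g_y$ is constant. So (2.1), (3.1) and Lemma 2.1 give
$$|\partial_y^2\mathcal G|+|\partial_y^3\mathcal G|\preceq\epsilon,\qquad\|\partial_y^iE(y)\|\preceq\sqrt\epsilon\quad(1\le i\le3).$$

For the constraints, change variables by $\Psi_y$. For $j\ne*$, the derivatives of $\pi_j$ are bounded by $C\int(1+\psi-U_j)U_j^p\preceq\epsilon$. Those of $\pi_*$ are $\tilde O(\epsilon\sum\sigma_j)$. Since $k\epsilon\lesssim1$, we obtain $|\partial_y^i\pi|\preceq\sqrt\epsilon$.

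Finally, $|\mathcal U|^{p-1}+\sum U_j^{p-1}\lesssim r^{-2}$. For $i\le3$, $m\le2$ and $\|\phi\|\le1$, Lemma 2.1 gives
$$\|\partial_y^iP\|\preceq1,\qquad\|\partial_y^i\partial_\phi^mQ\|\preceq\|\phi\|^{2-m},\qquad\|\partial_\phi^2Q(y,\phi)-\partial_\phi^2Q(y,0)\|\preceq\|\phi\|^{\min(1,p-1)}.$$
These estimates prove (ii) and the bound on $\nabla^2\mathcal L(0)$.

(iii) *Step 1: the $(\phi,c)$ block $\mathcal B$ has a uniformly bounded inverse.* It is self-adjoint, so it suffices to exclude a sequence with $\|\phi\|+|c|=1$ and $\mathcal B(\phi,c)\to0$.

Lemma 2.1 gives
$$\sum_{j\ne*}\int_{r_j>k^{-7/4}}U_j^{p-1}\phi^2\preceq k^{-1/2}\|\phi\|^2.\tag{4.3}$$
So we may truncate each $U_j^p\mathbf Y_j$, $j\ne*$, to $\{r_j<k^{-7/4}\}$.

A weak limit of $(\phi,c_*)$ then solves the homogeneous constrained problem for the bubble $1$ away from the circle. The circle has zero capacity, so the limit vanishes. Thus $c_*\to0$ and $\phi\to0$ in $L^2$.

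Let $\beta_j$ be a logarithmic cutoff equal to $1$ on $B(e_j,k^{-7/4})$ and supported in $B(e_j,k^{-3/2})$. Then $\|\nabla\beta_j\|_n\to0$. Also $f'(\mathcal U)-f'(U_j)\to0$ in $L^{n/2}$ on its support. Hence $(\beta_j\phi,c_j)$ solves the constrained problem for the single bubble $U_j$, with errors whose squares sum to $o(1)$ by Lemma 2.1. These problems are invertible and conformally equivalent to one another. So $\sum_j(\|\beta_j\phi\|^2+|c_j|^2)\to0$.

Testing the equation with $\phi$ and using (4.3) now gives $\|\phi\|^2=\int f'(\mathcal U)\phi^2+o(1)\to0$, a contradiction.

*Step 2: the full Hessian.* Make the linear substitution $\phi\mapsto\phi+\dot\Phi$. By Lemma 3.1, it and its inverse have norm $\tilde O(1)$. By Lemma 3.4 and (2.4), the $yy$ block becomes
$$\mathcal E''(0)[y,y]-\int E\ddot\Phi=H[y,y]+o(\epsilon[y]^2).$$

The $y\phi$ block becomes $J''(\mathcal U)[Z,\phi]+\int E\,\dot T\phi$. Since $|\dot T\phi|\lesssim|y|(k^{-1/2}|\nabla\phi|+|\phi|)$, Lemma 3.2 and (2.4) bound it by $o(\sqrt\epsilon\,[y])\|\phi\|$.

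The $yc_*$ block is $\int Z\mathbf Y_*=o(\sqrt\epsilon\,[y])$. For $j\ne*$, the $yc_j$ block is
$$\int(Z-Z_j)U_j^p\mathbf Y_j+\int A_j\,\partial_y(U_j^p\mathbf Y_j)=\tilde O(\sigma_j^*\epsilon).$$
Indeed, both integrands are $\tilde O(\sigma_j^*rd^{-2}U_j^p)$ on $B_j$, and the complement contributes $\tilde O(\sigma_j^*d^{n-1})$.

Thus the Hessian is $H\oplus\mathcal B+o(1)$ in the norm with $[y]$ in place of $|y|$. Lemma 3.3 and Step 1 finish the proof. ∎

By the contraction principle, $\mathcal L$ has a critical point $(y_\circ,\phi_\circ,c)$ of norm $\tilde O(\sqrt{\epsilon/k})$.

The right side of (4.1) is a function $\mathbb L(\mathbf p,u,c)$ of $u$, $c$ and the bubble parameters $\mathbf p=(\mathbf p_j)_{j\in I}$. Where $\partial_\phi\mathcal L=\partial_c\mathcal L=0$, the function $u$ is $C^3$, and the chain rule gives $\partial_y\mathcal L=\partial_{\mathbf p}\mathbb L\,\partial_y\mathbf p$. Moreover,
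$$\partial_{\mathbf p_j}\mathbb L=0\quad\Longrightarrow\quad c_j=0.\tag{4.4}$$
To see this, note that only the $j$-th constraint involves $\mathbf p_j$. In scale-invariant coordinates, its derivative in $\mathbf p_j$ is a fixed invertible matrix plus $O(\int|u-\varsigma_jU_j^y|(U_j^y)^p)=o(1)$.

The function $\mathbb L$ is conformally invariant. The conformal group and $Y$ together generate all variations of $\mathbf p$. Hence $c=0$, and
$$V=T_{y_\circ}(\mathcal U+\phi_\circ)$$
is an exact sign-changing solution on $S^n$. Its energy is $J(V)=J(\mathcal U)+\tilde O(\epsilon/k)$.

## 5. Transplanting the crown

### 5.1 Bubbles on $M$

We use conformal normal coordinates [LP, §5]. There are metrics $g_x=\Theta_x^{4/\nu}g$, smooth in $x$, with $\Theta_x=1+O(\operatorname{dist}(x,\cdot)^2)$. In $g_x$-normal coordinates $z$ at $x$,
$$\det g_x=1+O(|z|^{2n}),\quad\operatorname{Ric}_{g_x}(x)=0,\quad R_{g_x}=O(|z|^2),\quad\Delta R_{g_x}(x)=-\tfrac16|W(x)|^2.$$
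In the locally conformally flat case we take $g_x$ flat near $x$.

Let $\hat U_{x,\ell}=\Theta_x\,(2\ell/(\ell^2+|z|^2))^{\nu/2}$, cut off outside a fixed ball. Let $\hat{\mathbf Y}_{x,\ell}=(2\ell z,|z|^2-\ell^2)/(\ell^2+|z|^2)$. Away from the cutoff, $L_g\hat U-f(\hat U)=O(|z|^2\hat U)$. Integration and Taylor expansion of $R_{g_x}$ give
$$\begin{aligned}\|J_g'(\hat U_{x,\ell})\|&\lesssim(\ell^{\nu/2}+\ell^4)|\log\ell|,\\ J_g(\hat U_{x,\ell})&=\mathsf S-\mathsf a|W(x)|^2\ell^4+O((\ell^\nu+\ell^5)|\log\ell|).\end{aligned}\tag{5.1}$$
Here $\mathsf a>0$ if $n\ge7$, and we take $\mathsf a=0$ otherwise. These estimates persist under differentiation in $x$ and $\log\ell$, with the first read in the moving coordinates. The terms $\ell^4$ and $\ell^5$ are absent in the locally conformally flat case.

### 5.2 The positive background

Suppose that $M$ is not conformal to the sphere. By the theorems of Aubin and Schoen, its Yamabe constant is strictly smaller than that of $S^n$ [LP]. Consequently the set $\mathcal M$ of positive least-energy solutions is nonempty and compact in $C^\infty$. Let $\mathsf m$ be their energy.

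Choose a finite sum $\mathcal K$ of eigenspaces of $L_g$ such that $J_g''(u)$ is coercive on $\mathcal K^\perp$ for all $u\in\mathcal M$. Since $J_g''(u)[u,u]<0$, this form is nondegenerate on $\mathbb Ru\oplus\mathcal K^\perp$. By the analytic implicit function theorem in $C^{2,1/2}$,
$$\mathcal T=\{u\text{ near }\mathcal M:\ L_gu-f(u)\in\mathcal K,\ J_g'(u)u=0\}$$
is a real-analytic manifold of dimension $\dim\mathcal K-1$. Write its elements as $u_\tau$, and put
$$\mathcal J(\tau)=J_g(u_\tau)\ge\mathsf m,\qquad\mathcal K_\tau=\{h\in\mathcal K:\textstyle\int hu_\tau=0\}.$$

Then $J_g'(u_\tau)\in\mathcal K_\tau$, and $J_g''(u_\tau)$ is nondegenerate on $\mathcal K_\tau^\perp$. It follows that orthogonal projection $T_\tau\mathcal T\to\mathcal K_\tau$ is an isomorphism. Hence $\|J_g'(u_\tau)\|\asymp|\nabla\mathcal J|\lesssim(\mathcal J-\mathsf m)^{1/2}$.

Łojasiewicz's gradient inequality [Ł] gives $\alpha\in(0,\frac14]$ such that, near $\mathcal M$,
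$$\mathcal J-\mathsf m\lesssim|\nabla\mathcal J|^{1+2\alpha}.\tag{5.2}$$
Set $\delta=\epsilon k^{-\alpha}$.

### 5.3 Two placements

Let $\mathrm{St}$ be stereographic projection from $e_0$. An orthonormal frame $\mathfrak f$ at $x\in M$ fixes conformal normal coordinates $z$. A placement $\mathbf s$ determines a point $N\in S^n$ and conformal maps $\Gamma_y$ from $S^n\setminus\{\Psi_y(N)\}$ to these coordinates.

**Type A** (for $n\le11$, or $g$ locally conformally flat). Here $\mathbf s=(\tau,\mathfrak f)$, and
$$N=e_0,\qquad\mu=2\lambda u_\tau(x)^{-2/\nu},\qquad\Gamma_y=\mu\exp(2a_0/\nu)\,\mathrm{St}.$$

**Type B** (for $n\ge10$). Here $\mathbf s=(\mu,\mathfrak f,\mathsf R)$, with $\mu>0$ and $\mathsf R\in O(n+1)$, and
$$N=\mathsf R^{-1}e_0,\qquad\Gamma_y=\mu\,\mathrm{St}\circ\mathsf R\circ\mathsf R_y^{-1}.$$
The map $\mathsf R_y$ is the smallest rotation taking $N$ to $\Psi_y(N)$.

The map $\Gamma_y$ sends $U_j^y$ to a Euclidean bubble with centre $z_j$ and scale $\ell_j$. Let $x_j\in M$ have coordinates $z_j$, and put $\mathbf p_j=(x_j,\ell_j)$ and $\hat U_j=\hat U_{x_j,\ell_j}$. In particular $x_*=x$ and $\ell_*\asymp\mu$.

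There is one exception: **in type A we put $\hat U_0=u_\tau$.** By the choice of $\mu$, this has the same value at $x$ as the Euclidean bubble it replaces. A primed sum runs over $I$, omitting $j=0$ in type A.

Call $\mathbf s$ *admissible* if
$$\text{A:}\quad\mathcal J(\tau)\le\mathsf m+\delta\ \text{ and }\ k^{-8}|W(x)|^2\le\delta;\qquad\qquad\text{B:}\quad\sum\ell_j^4\le\delta\ \text{ at }y=0.$$

Put $\eta_j=\mu/r_j(N)$ and $\eta_*=\mu$, except that $\eta_0=0$ in type A. The formulas for stereographic projection give $\ell_j\asymp\mu\lambda/r_j(N)^2$ for $j\ne*$. For admissible $\mathbf s$ and nonexceptional $j$, it follows that
$$\ell_j\lesssim k^{-2},\qquad|z_j|+\ell_j\lesssim\eta_j\lesssim k^{-1},\qquad\sum\eta_j\preceq k^{-1},\qquad{\sum}'\ell_j^{\nu/2}\preceq\epsilon.\tag{5.3}$$
In type B we used $\eta_j^2\asymp\mu\ell_j/\lambda$. In type A we also have $\ell_j\lesssim(kj)^{-2}$ for $0<|j|\le k/2$.

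Since $\big||W(x_j)|-|W(x)|\big|\lesssim1/k$, (5.1) gives
$${\sum}'(J_g(\hat U_j)-\mathsf S)=-\mathsf a|W(x)|^2{\sum}'\ell_j^4+\tilde O(\epsilon k^{-1/2}).\tag{5.4}$$
The $y$-derivatives of this sum, of order at most three, are $\tilde O(\delta)$. In type A with $W\not\equiv0$, these estimates require $k^{-10}\lesssim\epsilon/k$. This is where $n\le11$ is used.

### 5.4 Comparison with the sphere

Fix a small $\rho_0>0$. Use $\Gamma_0$ to identify $\{|z|<3\rho_0\}\subset M$ with the complement in $S^n$ of a ball about $N$ of radius $\asymp\mu$. Let $\chi$ be a cutoff equal to $1$ for $|z|\le\rho_0/2$ and supported in $\{|z|<\rho_0\}$. Put $\mathcal O=M\setminus\{|z|<\rho_0/2\}$.

Where $|z|\asymp\rho_0$, the map $\Gamma_y\Psi_y\Gamma_0^{-1}$ is smoothly $O(|y|)$-close to the identity. Cut it off there to obtain a diffeomorphism $\hat\Psi_y$ of $M$ that agrees with it for $|z|\le\rho_0$. Put
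$$\hat T_y^{-1}u=\hat m_y\,u\circ\hat\Psi_y,\qquad\hat g_y=\hat m_y^{-4/\nu}\hat\Psi_y^*g.$$
For $|z|\le\rho_0$, we define the positive function $\hat m_y$ by requiring
$$\hat T_y^{-1}\hat U_j=T_y^{-1}U_j^y\quad\text{on }\tfrac12B_j\text{ if }j\ne*,\qquad\text{and on }\Omega\text{ if }j=*.\tag{5.5}$$
On $B_j\setminus\frac12B_j$ we interpolate with $\vartheta_j$. We extend $\hat m_y$ over $\mathcal O$ so that $\log(\mu^{\nu/2}\hat m_y)$ is uniformly smooth there. All choices are smooth in $(\mathbf s,y)$.

Define
$$\eta=\frac\mu{|\zeta-N|}+\sum_{j\ne*}\eta_j1_{B_j},\qquad\bar r=\min(r,|\zeta-N|),$$
with $\eta=1$ and $\bar r=\mu$ on $\mathcal O$.

In the coordinates $z$, the metric $g_x$ is Euclidean up to $O(|z|^2)$. The ratio of $\hat U_j$ to its Euclidean model is $1+O(|z|^2+\eta_j^2)$, and each derivative costs at most a factor $C(|z-z_j|+\ell_j)^{-1}$. For $u_\tau$, the ratio is smooth and equals $1+O(|z|)$. Hence, for $|z|\le\rho_0$,
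$$|\hat g_y-g_y|+\bar r^2|R_{\hat g_y}-R_{g_y}|\lesssim\eta,\qquad\frac{\hat T_y^{-1}\hat U_j}{T_y^{-1}U_j^y}=1+O(\eta+\eta_j).\tag{5.6}$$
The second estimate persists under $\bar r\nabla$. Both persist under three $y$-derivatives, because the logarithmic $y$-derivatives of the scales, and of distances under $\Psi_y$, are bounded.

We also have
$$\int\eta\,\bar r^{-2}\omega\preceq\epsilon/k.\tag{5.7}$$
Indeed, the terms $\eta_j1_{B_j}$ contribute $O(d^\nu\sum\eta_j)$. The term $\mu/|\zeta-N|$ contributes $\tilde O(\mu d^{n-3})$, and $\mathcal O$ contributes $O(\mu^\nu)$.

Finally, $\eta/\bar r\lesssim|\zeta-N|^{-1}+(kr)^{-1}$. By Lemma 2.1 and Hardy's inequality at $N$, the ratio of $\hat m_0$ to the stereographic weight is therefore a uniformly bounded multiplier of $H^1$. So for $\phi\in H^1(M,\hat g_0)$,
$$\|\chi\phi\|_{H^1(S^n)}\lesssim\|\phi\|,\qquad\int_M(|\nabla\phi|^2+\bar r^{-2}\phi^2)\preceq\|\phi\|^2.\tag{5.8}$$

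Set $\hat{\mathcal U}=\chi\mathcal U$ in type B, and $\hat{\mathcal U}=\chi\mathcal U+(1-\chi)\hat T_0^{-1}u_\tau$ in type A. In type A we can and do take $\hat T_y$ independent of $y$ on $\mathcal O$.

Define $\hat{\mathcal L}_{\mathbf s}$ by (4.1), using $J_g,\hat T_y,\hat{\mathcal U},\hat U_j,\hat{\mathbf Y}_j$. We rotate $\hat{\mathbf Y}_j$ by an orthogonal matrix so that its Euclidean model corresponds to $\mathbf Y_j^y$. In type A, the term with $j=0$ is replaced by $\int c_0u$, where $c_0\in\mathcal K_\tau$. Decompose $\hat{\mathcal L}_{\mathbf s}$ as in (4.2), with hats.

Below, terms in braces occur only in type A.

**Lemma 5.1.** *For admissible $\mathbf s$, the following hold together with three $y$-derivatives:*
$$\begin{aligned}\hat{\mathcal G}-\mathcal G&=\textstyle\sum_{j\in I}(J_g(\hat U_j)-\mathsf S)+\tilde O(\epsilon k^{-1/2}),\\ \hat E(y)\phi-E(y)(\chi\phi)&=\{J_g'(u_\tau)\hat T_y\phi\}+\tilde O(\sqrt{\epsilon/k})\|\phi\|,\\ \hat\pi-\pi&=\tilde O(\epsilon).\end{aligned}$$
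*In type A, the last assertion means for $j=0$ that $\hat\pi_0$ and $\pi_0$ are separately $\tilde O(\epsilon)$.*

*Proof.* Choose cutoffs $\kappa_j$ equal to $1$ on $\frac14B_j$ and supported in $\frac12B_j$. Choose $\kappa_*$ vanishing on $\bigcup2B_j$ and equal to $1$ outside $\bigcup3B_j$. Then
$$\mathcal U=\sum_{j\in I}\varsigma_j\kappa_jU_j+A,\qquad|A|+r|\nabla A|\lesssim\omega.$$
The terms of the sum have disjoint supports. By (5.5), they also represent the cut-off bubbles of $M$.

On $\mathcal O$, every term other than $u_\tau$ is $\tilde O(\epsilon)$ when expressed in the metric $g$, by (5.3). So the cutoff $\chi$ costs $\tilde O(\epsilon^2)$ in terms that are quadratic in these functions, and $\tilde O(\epsilon)\|\phi\|$ in the first variation.

Expand both functionals in $A$ about the sum of cut-off bubbles. By (5.6), the second-order remainders differ by $O(\int\eta\bar r^{-2}\omega^2)$. The terms of order zero and one split over $j$.

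In these terms, remove $\kappa_j$ from the bubble on both manifolds, and transfer it to $A$ in the first-order term. The changes are integrals over $\{\kappa_j\ne1\}$. By (2.1), (5.6) and (5.7), they differ between the two manifolds by a total of
$$O\Big(\int\eta\bar r^{-2}\omega\Big)+\tilde O\Big(\epsilon\sum\eta_j\Big)=\tilde O(\epsilon/k).$$

Bubbles on the sphere are exact solutions. What remains is therefore
$$\sum_j(J_g(\hat U_j)-\mathsf S)+\sum_j\varsigma_jJ_g'(\hat U_j)\hat T_y(\chi\kappa_jA).$$
We bound the terms of the second sum as follows.

- For nonexceptional $j\in\mathbb Z_k$, use (5.1) and $\|\kappa_jA\|\preceq\sqrt\epsilon$. These terms total $\tilde O(\epsilon k^{-1/2})$.
- For $j=*$, the error $O(|z|^2\hat U_*)$ becomes $O(\eta\bar r^{-2})$ on the sphere, so (5.7) applies.
- For $u_\tau$, a smooth function of size $O(\sqrt\delta)$ is paired with a function of $L^1$ norm $O(\sum'\ell_j^{\nu/2})$. This gives $\tilde O(\epsilon^{3/2})$.

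This proves the first estimate.

Apply the same decomposition to the first variation. The errors are now bounded by $\int\eta\bar r^{-2}\omega(|\phi|+\bar r|\nabla\phi|)$ and $\sum'\|J_g'(\hat U_j)\|\|\phi\|$. Both are $\tilde O(\sqrt{\epsilon/k})\|\phi\|$, by (5.1), (5.7) and (5.8). In the term involving $J_g'(u_\tau)$, we may drop $\kappa_0$, since $1-\kappa_0$ is supported in $|z|\lesssim1/k$.

Finally, for $j\neq*$, (5.6) bounds $\hat\pi_j-\pi_j$ by $C\int(\eta+\eta_j)U_j^p\sum_{i\in I\setminus\{j\}}U_i=\tilde O(\epsilon/k)$. For $j=*$ the bound is $C\int\eta(\psi+\omega)=\tilde O(\epsilon)$. In type A, $|\hat\pi_0|\lesssim\sum'\|\hat U_j\|_1=\tilde O(\epsilon)$.

Only the coefficients and the uncut bubbles depend on $y$. Since (5.1) and (5.6) persist under differentiation, so does each estimate above. ∎

**Proposition 5.2.** *For large $k$ and admissible $\mathbf s$, the function $\hat{\mathcal L}_{\mathbf s}$ has a unique critical point in the ball of radius $\sqrt\epsilon\,k^{-\alpha/4}$. Its critical value $\mathcal F(\mathbf s)$ is $C^2$ in $\mathbf s$, and uniformly in $\mathbf s$,*
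$$\mathcal F(\mathbf s)=J(V)+\{\mathcal J(\tau)-\mathsf S\}-\mathsf a|W(x)|^2{\sum}'\ell_j^4+o(\delta),\tag{5.9}$$
*where the $\ell_j$ are evaluated at $y=0$.*

*If $\mathbf s$ is a critical point of $\mathcal F$, then $u=\hat T_y(\hat{\mathcal U}+\phi)$ solves $L_gu=f(u)$. In type A, $\partial_\tau\mathcal F=0$ already implies $c_0=0$.*

*Proof.* We first verify (ii) and (iii) of Proposition 4.1 for $\hat{\mathcal L}_{\mathbf s}$. The bounds used for (ii) follow from Lemma 5.1, (5.4), (5.6) and (5.8).

In Step 1 of (iii), treat both $j=*$ and the bubble nearest to $N$ by weak limits, each in its own conformal frame. Each limit solves a single-bubble constrained problem away from a set of zero capacity. For the exceptional index in type A, that problem is
$$J_g''(u_\tau)\phi+c_0=0,\qquad\phi\perp\mathcal K_\tau,\qquad c_0\in\mathcal K_\tau .$$
All these problems have only the zero solution. So for these two indices, $c_j\to0$ and $\int\hat U_j^{p-1}(\hat T_0\phi)^2\to0$. On the other balls $B_j$ we have $\eta\lesssim1/k$, and the cutoff argument is unchanged.

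In Step 2, substitute $\phi\mapsto\phi+\chi\dot\Phi$. We have $|\dot\Phi|+r|\nabla\dot\Phi|\lesssim|y|\omega$ and $\|(1-\chi)\dot\Phi\|\preceq\epsilon|y|$. Thus (5.6)–(5.8) give
$$J''_{\hat g_0}(\hat{\mathcal U})[\chi\dot\Phi,\phi]-J''(\mathcal U)[\dot\Phi,\chi\phi]=\tilde O(\sqrt{\epsilon/k})\,|y|\,\|\phi\|.$$
Also $\hat P(0)\chi\dot\Phi-P(0)\dot\Phi=\tilde O(\epsilon|y|)$, exactly as for $\hat\pi-\pi$. By Lemma 5.1 and (5.4), the $yy$ block is again $H+o(\epsilon[y]^2)$, and the mixed blocks are again $o(\sqrt\epsilon\,[y])$. This proves (iii).

Start the contraction at the origin in type B. In type A, start at the point whose only nonzero coordinate is $c_0=-J_g'(u_\tau)$. This point has norm $O(\sqrt\delta)$, and the choice cancels the term in braces in Lemma 5.1. In both types, the gradient at the starting point has norm $\tilde O(\sqrt\epsilon\,k^{-\alpha})$.

We obtain a unique critical point, with value $\hat{\mathcal G}(0)+\tilde O(\epsilon k^{-2\alpha})$. This gives (5.9). The function $\hat{\mathcal L}$ is jointly $C^2$, so the critical point is $C^1$ in $\mathbf s$. Since $\partial_{\mathbf s}\mathcal F=\partial_{\mathbf s}\hat{\mathcal L}$ there, $\mathcal F$ is $C^2$.

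As in §4, the derivatives in $(\mathbf s,y)$ act only through $\mathbf p$ and, in type A, through $\tau$. The map to the nonexceptional parameters $(\mathbf p_j)$ is a submersion:

- In type A, fix $\tau$. The variables $x$ and $a_0$ control $\mathbf p_*$. Rotations of $\mathfrak f$ supply the missing variable $v_{k/4}$, and $Y$ supplies all the others.
- In type B, the variables $x$ and $\mu$ control $\mathbf p_*$. The map $\mathsf R\mapsto\mathsf R\mathsf R_y^{-1}$ is a local diffeomorphism, since $\partial_N\mathsf R_y=O(|y|)$. It supplies the missing variables $\xi_0$ and $v_{k/4}$.

So at a critical point of $\mathcal F$, (4.4) gives $c_j=0$ for every nonexceptional $j$.

In type A, a change of $\tau$ affects the nonexceptional $\mathbf p_j$ only through $\mu$. This is the same variation as a change of $a_0$, so it contributes nothing to $\partial_\tau\mathcal F$. The constraint says that the projection of $u$ to $\mathcal K$ is $\gamma$ times that of $u_\tau$, where $\gamma=1+o(1)$. Differentiating $\int c_0u_\tau=0$ therefore gives
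$$\partial_\tau\mathcal F=-\gamma\int c_0\,\partial_\tau u_\tau .$$
By §5.2, this vanishes only if $c_0=0$. ∎

## 6. Proof of Theorem 1.1

On the round sphere we take $u_k=V$. Otherwise we find a critical point of $\mathcal F$, in three cases. The energy formula then follows from (5.9), and §6.4 counts the nodal domains.

### 6.1 Dimension at most 9, or locally conformally flat

Use type A. The condition on $W(x)$ holds for all $x$, and the Weyl term in (5.9) is $o(\delta)$. The admissible set is the product of $\{\mathcal J\le\mathsf m+\delta\}$ with the frame bundle of $M$, so it is compact.

By (5.9), the minimum of $\mathcal F$ is not attained where $\mathcal J=\mathsf m+\delta$. It is therefore attained at an interior critical point.

### 6.2 Dimension 10 or 11, with $W(x_0)=0$ and $W\not\equiv0$

Use type A again. We first show that
$$\partial_\tau\mathcal F=0\quad\Longrightarrow\quad\mathcal J(\tau)-\mathsf m=o(\delta).\tag{6.1}$$

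At such a point $c_0=0$. By §5.2, every unit vector of $\mathcal K_\tau$ is the projection of a uniformly smooth function $h$ with $J_g''(u_\tau)h\in\mathcal K_\tau$. For $v=u-u_\tau$, the constraint gives $J_g''(u_\tau)[v,h]=0$. Testing the equation for $u$ with $h$, and using $p<2$, we obtain
$$|J_g'(u_\tau)h|\lesssim\int\min(v^2,|v|^p)+{\sum}'|c_j|\,\ell_j^{\nu/2}.$$

Write $v=v_1+v_2$, where $|v_1|\lesssim\sum'\hat U_j$ and $\|v_2\|^2\lesssim\epsilon$. Since $\nu/p>1$,
$$\|v_1\|_p^p\lesssim\Big({\sum}'\ell_j^{\nu/2p}\Big)^p\lesssim\epsilon.$$
Thus $|\nabla\mathcal J|\lesssim\epsilon$, and (5.2) proves (6.1).

Put $\mathcal F_0=\mathcal F-J(V)-\mathsf m+\mathsf S$. In (5.9) we have $\sum'\ell_j^4\asymp k^{-8}$. For a small constant $c>0$, choose a regular value $\delta'\in[c\delta/2,c\delta]$ of $k^{-8}|W|^2$. Let $\mathcal D$ be the frame bundle over $\{k^{-8}|W|^2\le\delta'\}$. It is a compact manifold with boundary.

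Fix $\tau_0\in\mathcal M$. By (5.9) and (6.1):

1. $\mathcal F_0\le o(\delta)$ on $\{\tau_0\}\times\mathcal D$;
2. $\mathcal F_0\ge\delta/2$ where $\mathcal J=\mathsf m+\delta$;
3. $\mathcal F_0\ge-o(\delta)$ where $x=x_0$;
4. $\mathcal F_0\le-c'\delta$, for some $c'>0$, at points over $\partial\mathcal D$ with $\partial_\tau\mathcal F=0$.

Let $\beta\ge0$ be a smooth function on $\mathcal D$ vanishing exactly on $\partial\mathcal D$. Flow $\{\tau_0\}\times\mathcal D$ along $-\nabla_\tau\mathcal F-\beta\nabla_{\mathfrak f}\mathcal F$. By 1 and 2, the flow exists for all positive times.

At each time, its $\mathcal D$-component is homotopic to the identity relative to $\partial\mathcal D$. By degree modulo 2 it is surjective, so some point lies over $x_0$. By 3 and compactness, there is a trajectory on which $\mathcal F_0\ge-o(\delta)$ for all time.

An accumulation point of this trajectory is a zero of the vector field. By 4, it does not lie over $\partial\mathcal D$. It is therefore a critical point of $\mathcal F$.

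### 6.3 Dimension at least 10, with $W$ nowhere zero

For an algebraic Weyl tensor $W$, put $h^W_{ij}(z)=W_{iljm}z^lz^m$. This field is trace-free and divergence-free, and $h^W(z)z=0$.

**Lemma 6.1.** *If $W\ne0$, there is a stereographic projection under which $V$ becomes a solution $\mathsf V$ on $\mathbb R^n$ with*
$$\mathsf B:=\int_{\mathbb R^n}h^W(\nabla\mathsf V,\nabla\mathsf V)>0.$$

*Proof.* Weyl tensors form a nontrivial irreducible representation of $O(n)$. In particular, $\mathsf B$ has mean zero over rotations of the projection. If the lemma fails, then $\mathsf B=0$ for every projection and every Weyl tensor.

Fix one projection. Let $\mathbb T$ be the trace-free part of $n\,d\mathsf V\otimes d\mathsf V-\nu\mathsf V\nabla^2\mathsf V$. It is $O(|z|^{2-2n})$ at infinity, and the equation gives $\operatorname{div}\mathbb T=0$. Integration by parts gives
$$\int\langle h^W,\mathbb T\rangle=2(n-1)\mathsf B.$$
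This integral is unchanged if $h^W$ is translated, because an affine symmetric tensor field is a symmetrized gradient.

Where $\mathsf V\ne0$, the tensor $\mathbb T$ is a constant multiple of $\mathsf V^2$ times the trace-free Ricci tensor of $|\mathsf V|^{4/\nu}dz^2$. So its pairing with an endomorphism field is Möbius invariant. Apply the inversion centred at an arbitrary point $z_0$. Since $h^W(z)z=0$, we obtain
$$\int|z-z_0|^{-4}\langle h^W(z-z_0),\mathbb T(z)\rangle\,dz=0\qquad\text{for all }z_0\text{ and all }W.$$

We have $|z|^{-4}h^W_{ij}=-\frac12W_{iljm}\partial_l\partial_m\log|z|$. Its Fourier transform is a nonzero multiple of $|\xi|^{-n}h^W_{ij}(\xi)$. Hence $\langle h^W(\xi),\hat{\mathbb T}(\xi)\rangle=0$ for every $W$ and every $\xi\ne0$.

The tensor $\hat{\mathbb T}(\xi)$ is trace-free and annihilates $\xi$. Every real symmetric tensor $S$ with these two properties has the form $h^W(\xi)$: take for $W$ a multiple of the Kulkarni–Nomizu product of $S$ with $\xi\otimes\xi-|\xi|^2\mathrm{Id}/\nu$. Thus $\mathbb T=0$.

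This says that $|\mathsf V|^{-2/\nu}$ has pure-trace Hessian on each nodal domain. It is therefore a quadratic polynomial there. This is impossible, since it tends to infinity at the nodal set. ∎

Use type B, and fix a large $k$. We determine the behaviour of $\mathcal F$ as $\mu\to0$.

The map $\Gamma_{y_\circ}$ sends $V$ to a function $\mu^{-\nu/2}\mathsf V(z/\mu)$. As $\mathsf R$ varies, $\mathsf V$ runs through all stereographic images of $V$. Put
$$u_{\mathbf s}=\chi\,\Theta_x\,\mu^{-\nu/2}\mathsf V(z/\mu).$$
We have $g_x^{ij}=\delta_{ij}+\frac13h^{W(x)}_{ij}+O(|z|^3)$. Since $n\ge10$, the decay of $\mathsf V$ gives
$$J_g(u_{\mathbf s})=J(V)+\tfrac16\mathsf B\mu^2+O_k(\mu^3),\qquad\|J_g'(u_{\mathbf s})\|=O_k(\mu^2).$$

The function $u_{\mathbf s}$ satisfies the constraints at $y_\circ$ up to $O_k(\mu^2)$. Indeed, $V$ satisfies them exactly, and the bubbles differ from their Euclidean models by factors $1+O_k(|z|^2+\mu^2)$.

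Write $u_{\mathbf s}=\hat T_{y_\circ}(\hat{\mathcal U}+\phi_{\mathbf s})$. Then $\|\phi_{\mathbf s}-\chi\phi_\circ\|\to0$ as $\mu\to0$. So $(y_\circ,\phi_{\mathbf s},0)$ lies well inside the ball of Proposition 5.2, and $\nabla\hat{\mathcal L}_{\mathbf s}=O_k(\mu^2)$ there. By uniqueness, the critical point lies within $O_k(\mu^2)$ of it. Consequently
$$\mathcal F(\mathbf s)=J(V)+\tfrac16\mathsf B\mu^2+O_k(\mu^3),$$
uniformly in $\mathfrak f$ and $\mathsf R$.

Thus $\mathcal F\to J(V)$ as $\mu\to0$, and $\sup\mathcal F>J(V)$ by Lemma 6.1. On the boundary $\sum\ell_j^4=\delta$, (5.9) and $\min|W|>0$ give $\mathcal F<J(V)$. Hence $\mathcal F$ has an interior maximum.

### 6.4 The nodal domains

Work in the metric $\hat g_y$, where the solution is $u=\hat{\mathcal U}+\phi$ and $|y|+\|\phi\|/\sqrt\epsilon\lesssim k^{-\alpha/4}$. Put $c=\alpha/(10n)$. In type A let $G=M$, and read $\psi$ as $\hat{\mathcal U}$ on $\mathcal O$. In type B let $G=\{|\zeta-N|\ge k^{-2c}r(N)\}$.

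Rescale the equation for $\phi$ on a ball of radius $\bar r/10$ centred in $G$. Its source is in divergence form. By (2.3), (3.1), (5.5) and (5.6), the rescaled source has size $\tilde O(k^{-\alpha/4})(1+\psi)$. Its potential is bounded, apart from a term that is small in $L^{n/2}$. Small-energy elliptic regularity gives
$$|\phi|\preceq\bar r^{-\nu/2}\|\phi\|+k^{-\alpha/4}(1+\psi)\preceq k^{-\alpha/8}(1+\psi)\qquad\text{on }G.\tag{6.2}$$

On the arc of the circle in $\Sigma_j$, the function $\sum_{i\ne j}U_i$ is even about $e_j$ and convex, by (3.4). Since $b$ is uniformly Lipschitz, (2.2) gives $A_j\ge-Cd$ on that arc. Also $U_j\gtrsim1/\log k$ there. Hence $\mathcal U\gtrsim(1+\psi)/\log k$ on the tube of radius $dk^{-c}$ about the circle. (For $n=3$, it is essential here that (2.2) includes the correction $w$.)

By (6.2), $u>0$ on the intersection of this tube with $G$, together with $\mathcal O$ in type A. Likewise $u<0$ on $G\cap\{r>1/\log k\}$, where $\mathcal U\to-1$. Both sets are connected.

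By (2.1) and $\|\phi\|\to0$, the integral of $|u|^{p+1}$ over the complement of these two sets tends to $0$. On every nodal domain, testing the equation with $u$ and applying the Sobolev inequality bounds this integral below by a positive constant. So every nodal domain meets one of the two sets, and there are exactly two.

The same argument applies to $V$ on the sphere, with $G=S^n$ and $\alpha=\frac14$. This completes the proof of Theorem 1.1. ∎
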